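\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}[1]{\mathfrak{#1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\II}{I\!I}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Isoparametric foliations]{Isoparametric Foliations\\ on Symmetric Spaces of Noncompact Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Riemannian foliation is isoparametric if it has flat sections and its mean curvature vector is basic. In codimension one this says that the leaves are equidistant hypersurfaces of constant mean curvature. We prove that every isoparametric foliation on a Riemannian symmetric space of noncompact type is homogeneous, and we thereby classify these foliations in every rank and codimension.

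In particular, on every such space, including the quaternionic and octonionic hyperbolic spaces, a complete isoparametric hypersurface without focal points is an orbit of a codimension one subgroup of a solvable Iwasawa group.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a complete Riemannian manifold and $\cF$ a Riemannian foliation on $M$ of codimension $q\geq1$. All foliations in this paper are regular. A section of $\cF$ is a complete connected totally geodesic submanifold of dimension $q$ that is perpendicular to the leaves it meets. The foliation is hyperpolar if every point lies on a flat section, which is automatic for $q=1$. It is \emph{isoparametric} if it is hyperpolar and the mean curvature vector of its leaves is basic. The leaves are then isoparametric submanifolds with flat sections in the sense of Heintze, Liu and Olmos \cite{HLO}. The foliation is homogeneous if its leaves are the orbits of a group of isometries. Hyperpolar homogeneous foliations are isoparametric, and the central question about isoparametric submanifolds is to what extent a converse holds. For spheres and symmetric spaces of compact type we refer to the homogeneity theorems of Thorbergsson \cite{Th} and Christ \cite{Ch}.

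On symmetric spaces of noncompact type the homogeneous theory is well developed. Berndt and Tamaru \cite{BT} classified the homogeneous foliations of codimension one, and Berndt, D\'iaz-Ramos and Tamaru \cite{BDT} the hyperpolar homogeneous foliations. For recent work on homogeneous hypersurfaces and polar homogeneous foliations see \cite{SS} and \cite{DL}. Much less is known without homogeneity. Isoparametric submanifolds of real hyperbolic spaces were classified by Cartan \cite{Ca} and Wu \cite{Wu}, and isoparametric hypersurfaces of complex hyperbolic spaces by D\'iaz-Ramos, Dom\'inguez-V\'azquez and Sanmart\'in-L\'opez \cite{DDS}. There are also classifications in some products, such as $\R H^2\times\R H^2$ \cite{GMY}, and results for curvature-adapted hypersurfaces \cite{Ko}. For the quaternionic and octonionic hyperbolic spaces, and for irreducible spaces of higher rank, the classification of isoparametric hypersurfaces is an open problem; see the survey \cite{Su}. Inhomogeneous examples exist in most hyperbolic spaces \cite{DD} and in every space of rank at least three \cite{DS}, and all of these have a focal submanifold.

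In this paper we settle the case without focal points, for all symmetric spaces of noncompact type and all codimensions. To our knowledge the result is new, already for hypersurfaces, in $\mathbb HH^n$, in $\mathbb OH^2$ and in every irreducible space of rank at least two. We do not classify isoparametric submanifolds that have focal points.

We first recall the examples from \cite{BDT}. Let $M=G/K$ be a symmetric space of noncompact type, $\g g=\g k\oplus\g a\oplus\g n$ an Iwasawa decomposition and $\Lambda$ the set of simple restricted roots. A subset $\Phi\subset\Lambda$ determines a splitting $\g a=\g a^\Phi\oplus\g a_\Phi$, with $\g a^\Phi$ spanned by $\Phi$, and a horospherical decomposition $M=F^s_\Phi\times A_\Phi\times N_\Phi$. If the roots in $\Phi$ are mutually orthogonal, then $F^s_\Phi$ is a product of hyperbolic spaces. In this case choose a line $\ell_\alpha\subset\g g_\alpha$ for each $\alpha\in\Phi$ and a linear subspace $V\subset\g a_\Phi$. The orbits of the connected subgroup with Lie algebra
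\[
\g s_{\Phi,V}=(\g a^\Phi\oplus V)\oplus\Bigl(\g n\ominus\bigoplus_{\alpha\in\Phi}\ell_\alpha\Bigr)
\]
form a foliation $\cF_{\Phi,V}$. We exclude $(\Phi,V)=(\emptyset,\g a)$. On a hyperbolic space, $\cF_{\Lambda,\{0\}}$ is called the solvable foliation. In general, $\cF_{\Phi,V}$ is the product of the solvable foliations on the factors of $F^s_\Phi$, the foliation of $A_\Phi$ by translates of $V$, and $N_\Phi$.

\begin{maintheorem}
Let $M$ be a connected Riemannian symmetric space of noncompact type.
\begin{itemize}
\item[(i)] The foliations $\cF_{\Phi,V}$ are isoparametric.
\item[(ii)] Every isoparametric foliation on $M$ is isometrically congruent to one of the foliations $\cF_{\Phi,V}$. In particular, it is homogeneous.
\end{itemize}
\end{maintheorem}

Part (i) is immediate from \cite{BDT}. In codimension one, part (ii) determines all entire solutions of the system $|\nabla f|=1$, $\Delta f=h(f)$ on $M$. The condition on the mean curvature cannot be omitted, as the parallel curves of a small perturbation of a geodesic in $\R H^2$ show.

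The idea that we take from \cite{BDT} is to place the Lie algebra of the foliation in a maximally noncompact Borel subalgebra, and then to locate everything that is not horospherical in a set of simple roots. Here no Lie algebra is given, so we have to produce one. We push the foliation to infinity along a section. The transvections along the normal geodesics of the limit foliation span a solvable subalgebra, to which the Borel step applies. Comparing the limits in different directions yields the set $\Phi$ and shows that the original foliation is invariant under $N_\Phi$.

Some other ingredients have well-known antecedents. The use of bounded Taylor coefficients in Lemma~\ref{jets} is modelled on rigidity arguments for Anosov flows \cite{BFL}. The identity in Section~\ref{secCartan} extends Cartan's formula to complex focal points, for which Koike \cite{Ko} has a version in the curvature-adapted case. We derive it from the meromorphy of an asymptotic expansion, in the way that locus equations arise for Schr\"odinger operators \cite{CFV}. The quadratic pencil in Section~\ref{secRankOne} plays the role of the lift to anti-de Sitter space in \cite{DDS}.

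The paper is organized as follows. Section~\ref{secPrel} fixes notation. In Section~\ref{secIso} we attach a Lagrangian subspace of Killing fields to an isoparametric foliation. Section~\ref{secRed} reduces the problem to a boundary component $F^s_\Phi$. In Section~\ref{secCartan} we prove the Cartan type identity and deduce that $\Phi$ is orthogonal. Section~\ref{secRankOne} treats hyperbolic spaces, and Section~\ref{secClass} completes the classification.

\section{Riemannian symmetric spaces of noncompact type}\label{secPrel}

Our general references are \cite{He} and \cite{Kn}. Let $G$ be the identity component of the isometry group of $M$, let $o\in M$, and let $\g g=\g k\oplus\g p$ be the Cartan decomposition at $o$, with involution $\theta$. We denote by $B$ the invariant symmetric bilinear form on $\g g$ that restricts to the metric on $\g p=T_oM$. It is a positive multiple of the Killing form on each simple ideal, and $\langle Y,Z\rangle=-B(Y,\theta Z)$ is an inner product. The orthogonal projection onto a subspace $\g u$ is written $\pi_{\g u}$. Let $\g p_x$ be the space of infinitesimal transvections at $x\in M$, and $Y^*$ the Killing field of $Y\in\g g$. Then $\langle X^*,Y^*\rangle_x=B(X,Y)$ for $X\in\g p_x$ and $Y\in\g g$.

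For a maximal abelian subspace $\g a\subset\g p$ we regard the restricted roots $\lambda\in\Sigma$ as vectors in $\g a$. A positive system $\Sigma^+$ determines $\Lambda$, $\g n$ and $\rho=\frac12\sum_{\lambda\in\Sigma^+}(\dim\g g_\lambda)\lambda$. The conjugates of $\g a\oplus\g n$ are called Iwasawa subalgebras. Since $AN$ is transitive on $M$, each of them arises from a choice of $\g a\subset\g p$ and $\Sigma^+$, and $\g a$ is its intersection with $\g p$. By Mostow's description of maximal solvable subalgebras \cite{Mo}, a solvable subalgebra whose elements have only real eigenvalues on $\g g$ lies in an Iwasawa subalgebra.

For $\Phi\subset\Lambda$ we have the parabolic subalgebra $\g q_\Phi=\g l_\Phi\oplus\g n_\Phi$, where $\g l_\Phi$ is the centralizer of $\g a_\Phi$, and $B(\g q_\Phi,\g n_\Phi)=0$. The boundary component $F_\Phi^s$ is the orbit through $o$ of the semisimple part of $\g l_\Phi$. It is totally geodesic, with maximal flat $\exp(\g a^\Phi)\cdot o$ and simple roots $\Phi$. The group $A_\Phi N_\Phi$ acts freely on $M$ with minimal orbits, and $F^s_\Phi$ meets each orbit once and perpendicularly \cite{Ta,Do}. Hence the gradient and the Laplacian of an $A_\Phi N_\Phi$-invariant function can be computed on $F^s_\Phi$.

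\section{Isoparametric foliations}\label{secIso}

The foliation $\cF_{\Phi,V}$ is hyperpolar and homogeneous by part (i) of the Main Theorem of \cite{BDT}, whose proof does not depend on the scaling of the factors of $M$. Its mean curvature vector is invariant under the group, hence basic. This proves part (i) of our theorem.

Now let $\cF$ be any isoparametric foliation on $M$. It is transversally modelled on a Euclidean space $\g v$ of dimension $q$. As $M$ is complete and simply connected, the leaves are the fibres of a Riemannian submersion $f:M\to\g v$. The horizontal distribution of $f$ is integrable, and
\[
\Delta f=h\circ f
\]
for a smooth map $h:\g v\to\g v$. We call a Riemannian submersion with these two properties an \emph{isoparametric map}.

For $v\in\g v$ put $f_v=\langle v,f\rangle$, and let $X_v(x)\in\g p_x$ be the transvection with value $\nabla f_v$ at $x$. Then
\begin{equation}\label{df}
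df_v(Y^*)=B(X_v,Y)\qquad(Y\in\g g).
\end{equation}
The elements $X_v(x)$, $v\in\g v$, commute because the sections are flat. They define a map $X:M\to\Hom(\g v,\g g)$. We normalize $f(o)=0$ and identify $\g v$ with an abelian subspace of $\g p$ by $X_v(o)=v$. Everything below can be done at any other base point $x$, which we then indicate by a subscript.

Let $\g l$ be the centralizer of $\g v$ in $\g g$, let $L$ be the corresponding connected group, and put $\g m=\g g\ominus\g l$. We call $v\in\g v$ \emph{generic} if its centralizer is $\g l$. Let $S_v$ be the Hessian of $f_v$ at $o$, and $C_v$ the nonnegative square root of $\ad(v)^2$ on $\g p$.

\begin{lemma}\label{riccati}
We have $-C_v\leq S_v\leq C_v$. In particular, $S_v$ vanishes on $\ker C_v$.
\end{lemma}

\begin{proof}
The flow lines of $\nabla f_v$ are geodesics. In a parallel frame, the differential of the flow at $o$ is
\[
\frac{\sinh tC_v}{C_v}\,\bigl(C_v\coth tC_v+S_v\bigr).
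\]
It is invertible for all $t\ne0$. So the symmetric operator in brackets is positive definite for all $t>0$ and negative definite for all $t<0$. Now let $t\to\pm\infty$.
\end{proof}

\begin{proposition}\label{gauss}
There is a linear map $\kappa:\g m\cap\g p\to\g m\cap\g k$ with $[\kappa w,v]=S_vw$ for all $v\in\g v$. Put
\[
\cL=\{w+\kappa w:w\in\g m\cap\g p\}.
\]
The map $X$ has constant rank and takes values in one $G$-orbit. Its fibre through $o$ is $L\cdot o$, and the image of $dX_o$ is $[\cL,X(o)]$. The norm of $\kappa_x$ is bounded independently of $x$.
\end{proposition}

\begin{proof}
For $w\in\g p$ we have $dX_v(w)=[w,v]+S_vw$. By Lemma~\ref{riccati}, $S_v$ vanishes on $\g l\cap\g p$ and has values in $\g m$. Differentiating $[X_v,X_{v'}]=0$ gives $[S_vw,v']=[S_{v'}w,v]$. Fix a generic $v'$ and define $\kappa w\in\g m\cap\g k$ by $[\kappa w,v']=S_{v'}w$. Then $S_vw-[\kappa w,v]$ lies in $\g m$ and commutes with $v'$, so it is zero. Thus $dX(w)=[w+\kappa w,X(o)]$ for $w\in\g m\cap\g p$, and $dX=0$ on $\g l\cap\g p$.

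It follows that the traces of all powers of $\ad X_v$ are constant on $M$. Hence $X$ has constant rank, and being tangent to the $G$-orbits it stays in one of them. The fibre through $o$ is a closed submanifold of dimension $\dim\g l\cap\g p$. It is contained in the connected manifold $\{x:\g v\subset\g p_x\}=L\cdot o$ of the same dimension, so the two coincide. The bound on $\kappa_x$ follows from Lemma~\ref{riccati} and the constancy of the eigenvalues of $\ad X_{v'}$.
\end{proof}

Let $\mathcal Y$ be the germ at $X(o)$ of the image under $X$ of a neighbourhood of $o$. Since the fibre is connected, every point of $L\cdot o$ gives the same germ. Therefore, for $g\in L$, the isoparametric map $f\circ g-f(g\cdot o)$ has the same $\g v$, and its germ and subspace are $\Ad(g^{-1})\mathcal Y$ and $\Ad(g^{-1})\cL$.

For generic $v$ and $Z\in\g m$ write $Z=Z^++Z^-$ according to the signs of the eigenvalues of $\ad v$. For $Z=w+\kappa w\in\cL$ put $a=\pi_{\g p}Z^+$ and $b=\pi_{\g p}Z^-$. Then
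\begin{equation}\label{ab}
w=a+b,\qquad S_vw=C_v(b-a).
\end{equation}

\begin{lemma}\label{lagr}
For every $v\in\g v$ the form $\omega_v(Z,Z')=B([v,Z],Z')$ vanishes on $\cL$. If $v$ is generic, then $\cL$ is Lagrangian in $(\g m,\omega_v)$, and $Q_v(Z,Z')=\omega_v(Z^+,Z')$ is symmetric and positive semidefinite on $\cL$. If $Z\in\cL$ and $Q_v(Z,Z)=0$, then $Z^\pm\in\cL$.
\end{lemma}

\begin{proof}
The first assertion is the symmetry of $S_v$. For generic $v$ the form $\omega_v$ is nondegenerate on $\g m$, and $2\dim\cL=\dim\g m$. On $\cL$ we have $Q_v(Z,Z')-Q_v(Z',Z)=\omega_v(Z,Z')=0$. By \eqref{ab} and Lemma~\ref{riccati},
\[
2Q_v(Z,Z)=4\langle C_va,b\rangle=\langle C_vw,w\rangle-\langle C_v^{-1}S_vw,S_vw\rangle\geq0 .
\]
If $Q_v(Z,Z)=0$, then $\omega_v(Z^+,\cL)=0$, and so $Z^+\in\cL$.
\end{proof}

Let $d=\dim\cL$. The projection $\g m\to\g m\cap\g p$ and a volume form on $\g m\cap\g p$ define a linear form $\det$ on $\bigwedge^d\g m$. Let $\bL$ be the generator of $\bigwedge^d\cL$ with $\det\bL=1$, and put
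\[
D(g)=\det\bigl(\Ad(g^{-1})\bL\bigr)\quad(g\in L),\qquad D(v)=D(\exp v)\quad(v\in\g v).
\]
Let $L'\subset L$ be the connected subgroup with Lie algebra $\g l\ominus\g v$.

\begin{lemma}\label{volume}
\begin{itemize}
\item[(i)] For some $c>0$ we have $c^{-1}|\Ad(g^{-1})\bL|\leq D(g)\leq c\,|\Ad(g^{-1})\bL|$ for all $g\in L$.
\item[(ii)] $h=\nabla\log D$ on $\g v$, and $D(\exp(v)g)=D(v)D(g)$ for $v\in\g v$ and $g\in L'$.
\item[(iii)] The map $f$ is real analytic. The maps $f\circ g-f(g\cdot o)$, $g\in G$, have locally uniformly bounded derivatives of each order. Every sequence of them has a subsequence converging smoothly to an isoparametric map.
\end{itemize}
\end{lemma}

\begin{proof}
The spaces $\Ad(g^{-1})\cL$ are graphs of bounded slope over $\g m\cap\g p$, which gives (i). Since $\pi_{\g p}[-v,w+\kappa w]=S_vw$, the derivative of $\log D(g\exp tv)$ at $t=0$ is $\Delta f_v(g\cdot o)$. By \eqref{df}, $f(\exp(v)g\cdot o)=v$ for $g\in L'$. This gives (ii).

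On $\g v$ the function $D$ is an exponential polynomial, and by (i) each of its derivatives is bounded by a multiple of $D$. So $h$ is analytic and all its derivatives are bounded. Part (iii) follows from elliptic regularity applied to $\Delta f=h\circ f$, since $df$ is bounded.
\end{proof}

The next lemma turns a symmetry of $\cL$ into a symmetry of the foliation.

\begin{lemma}\label{jets}
Let $H\in\g l\cap\g p$ satisfy $[H,\cL]\subset\cL$.
\begin{itemize}
\item[(i)] For each $v\in\g v$ the function $B(X_v,H)$ is constant on $M$.
\item[(ii)] If $\ad H$ has no negative eigenvalue on $\cL$, then every $X_v(x)$ lies in the sum of the eigenspaces of $\ad H$ with nonnegative eigenvalues.
\end{itemize}
\end{lemma}

\begin{proof}
The self-adjoint operators $\tau_t=\Ad(\exp tH)$ on $\Hom(\g v,\g g)$ fix $X(o)$ and preserve $\mathcal T=[\cL,X(o)]$. Write $\mathcal Y-X(o)$ as the graph of an analytic germ $\psi:\mathcal T\to\mathcal T^\perp$. The corresponding germ for $f\circ\exp tH$ is $\tau_{-t}\circ\psi\circ\tau_t$. The maps $X$ of these foliations all have the same differential at $o$, and their higher derivatives are bounded by Lemma~\ref{volume}. So each Taylor coefficient of $\tau_{-t}\circ\psi\circ\tau_t$ is bounded for $t\in\R$. As $\tau_t$ is diagonalizable with positive eigenvalues, these coefficients are independent of $t$. Hence $\psi$ commutes with $\tau_t$.

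Under the hypothesis of (ii), $\psi$ therefore has no component of negative weight. This proves (ii) near $o$, and on $M$ by analyticity.

For (i), the vector field $Y\mapsto[H,Y]$ is tangent to $\mathcal Y$. So for $x$ near $o$ there is $Z\in\cL_x$ with $[H,X(x)]=[Z,X(x)]$. The derivatives of $B(X_v,H)$ at $x$ are
\[
B([Z',X_v(x)],H)=B(Z',[X_v(x),Z]),\qquad Z'\in\cL_x .
\]
They vanish by Lemma~\ref{lagr}, and analyticity concludes the proof.
\end{proof}

\section{Reduction to a boundary component}\label{secRed}

We begin with the foliations that occur as limits at infinity.

\begin{proposition}\label{constant}
If $h$ is constant, then there is an Iwasawa subalgebra $\g a\oplus\g n$ with $\g v\subset\g a\subset\g p$ and $\cL=\g n\cap\g m$.
\end{proposition}

\begin{proof}
Fix a generic $v$. By Lemma~\ref{volume}, $e^{-t\langle h,v\rangle}\Ad(\exp(-tv))\bL$ is bounded for $t\in\R$, hence constant. So $[v,\cL]\subset\cL$, and Lemma~\ref{jets} gives $B(X_v(x),v)=|v|^2$ for all $x$. By \eqref{df}, $\exp tv$ preserves $df_v$, and therefore $\Ad(\exp tv)$ preserves the set $\mathcal X=X_v(M)$. The base point was arbitrary. Thus, for all $Y,Y'\in\mathcal X$,
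\[
B(Y,Y')=|v|^2,\qquad \Ad(\exp tY)Y'\in\mathcal X .
\]

Let $\g r$ be the span of $\mathcal X-v$. Then $B$ vanishes on $\g r$, and $\g s=\R v\oplus\g r$ is a subalgebra with $[\g s,\g s]\subset\g r$. A nonzero semisimple subalgebra of $\g g$ contains a nonzero element acting semisimply on $\g g$ with imaginary eigenvalues, and $B$ is negative on such an element. Hence $\g s$ has no Levi factor and is solvable. It is spanned by transvections, so by Lie's theorem all its elements have real eigenvalues.

Consequently $\g s$ lies in an Iwasawa subalgebra $\g a\oplus\g n$ with $v\in\g a\subset\g p$. Since $v$ is generic, $\g v\subset\g a$. Since $B$ vanishes on $\g r$, we have $\g r\subset\g n$. Now $[\cL,v]\subset\g r$ gives $\cL\subset\g n\cap\g m$, and the dimensions agree.
\end{proof}

We return to an arbitrary isoparametric map. Call $v\in\g v$ \emph{very generic} if it is generic and separates the weights of $\g v$ on $\bigwedge^d\g m$. For such $v$ the limit
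\[
\cL(v)=\lim_{t\to\infty}\Ad(\exp tv)\cL
\]
exists and is $\g v$-invariant. It is the Lagrangian of a subsequential limit of $f\circ\exp(-tv)+tv$. By Lemma~\ref{volume}(ii) this limit map has constant $h$, so Proposition~\ref{constant} applies to $\cL(v)$.

Fix a very generic $v_0$, and let $\g a\oplus\g n$ be an Iwasawa subalgebra with $\g v\subset\g a\subset\g p$ and $\cL(v_0)=\g n\cap\g m$. Roots will refer to this $\g a$.

\begin{lemma}\label{levi}
The subalgebra $(\g a\ominus\g v)\oplus(\g n\cap\g l)$ normalizes $\cL$. For each very generic $v$, the space $\cL(v)\oplus(\g n\cap\g l)$ is the sum of the root spaces of a positive system $\Sigma^+(v)$.
\end{lemma}

\begin{proof}
Let $g$ belong to the connected subgroup of $L'$ with this Lie algebra. Then $\Ad(g^{-1})$ acts on $\bigwedge^d\cL(v_0)$ by a positive character $\chi(g)$. By Lemma~\ref{volume}(ii),
\[
D(g)=\lim_{t\to\infty}\frac{D(\exp(-tv_0)g)}{D(-tv_0)}=\chi(g).
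\]
So $\chi(g)^{-1}\Ad(g^{-1})\bL$ is bounded, by Lemma~\ref{volume}(i). Bounded orbits of real diagonalizable or unipotent one-parameter groups are points. This proves the first assertion.

Write $\cL(v)=\g n'\cap\g m$ for an Iwasawa subalgebra $\g a'\oplus\g n'$ as in Proposition~\ref{constant}. The normalizer of $\cL(v)$ in $L$ is parabolic. Its Lie algebra contains the Iwasawa subalgebra $\g a'\oplus(\g n'\cap\g l)$ of $\g l$, and by the first assertion also $\g a\oplus(\g n\cap\g l)$. An element of the normalizer conjugates the first to the second. Hence $\g a\oplus(\g n\cap\g l)\oplus\cL(v)$ is an Iwasawa subalgebra of $\g g$.
\end{proof}

Put $\g a_0=\{H\in\g a:[H,\cL]\subset\cL\}$ and $\g a^0=\g a\ominus\g a_0$. By Lemma~\ref{levi}, $\g a^0\subset\g v$. Decompose $\cL=\bigoplus_\mu\cL_\mu$ into weight spaces of $\g a_0$.

\begin{lemma}\label{nonzero}
If $\mu\neq0$, then $\cL_\mu$ is $\g a$-invariant. Hence $\cL_\mu\subset\cL(v)$ for all very generic $v$.
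\end{lemma}

\begin{proof}
For generic $v$ the form $Q_v$ is $\g a$-invariant, so it vanishes on $\cL_\mu$. By Lemma~\ref{lagr}, $\cL_\mu$ is preserved by $Z\mapsto Z^\pm$. Varying $v$ we obtain $\cL_\mu=\bigoplus_R\cL_{\mu,R}$. Here $R$ runs over the open rays in $\g v$, and $\cL_{\mu,R}$ lies in the sum of the root spaces of
\[
\Sigma_{\mu,R}=\{\lambda\in\Sigma:\pi_{\g a_0}\lambda=\mu,\ \pi_{\g v}\lambda\in R\}.
\]

Suppose that $\cL_{\mu,R}$ is not $\g a$-invariant. Then $\Sigma_{\mu,R}$ contains two distinct roots $\lambda_1,\lambda_2$. Their difference lies in $\g a^0\subset\g v$, so it is parallel to $R$. Hence $R\subset\g a^0$ and $\Sigma_{\mu,\pm R}=\Sigma\cap(\mu\pm R)$. In particular $\langle\lambda_1,\lambda_2\rangle>0$, and $\lambda_2-\lambda_1$ is a root. Reflection in this root shows that $\Sigma_{\mu,-R}\neq\emptyset$.

Let $v$ be very generic. The limits of $\cL_{\mu,R}$ in the directions $v$ and $-v$ are different and have the same dimension. They are given by $\Sigma^+(\pm v)\cap\Sigma_{\mu,R}$. Order the line through $\mu$ parallel to $R$ in the direction of $R$. A positive system meets the roots on this line in an upper or a lower segment. So one of the two intersections is a proper nonempty upper segment of $\Sigma_{\mu,R}$, and the other is a proper nonempty lower segment. The first positive system then contains no root of $\Sigma_{\mu,-R}$, while the second contains all of them. This is impossible, since the two limits of $\cL_{\mu,-R}$ have the same dimension.
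\end{proof}

For an indivisible root $\lambda$ put $\g m^\lambda=\g g_\lambda\oplus\g g_{2\lambda}\oplus\g g_{-\lambda}\oplus\g g_{-2\lambda}$ and $\cL^\lambda=\cL\cap\g m^\lambda$. We say that an isoparametric map is of \emph{maximal type} if $\g v=\g a$ and, for some positive system,
\begin{equation}\label{maximal}
\cL=\bigoplus_{\lambda}\cL^\lambda,\qquad\cL\cap\theta\g n=0,\qquad\cL^\alpha\cap\g n=0\ \text{ for all }\alpha\in\Lambda,
\end{equation}
where $\lambda$ runs over the indivisible positive roots.

\begin{theorem}\label{reduction}
Let $f$ be an isoparametric map. For a suitable Iwasawa decomposition there are a subset $\Phi\subset\Lambda$ with $\g a^\Phi\subset\g v\subset\g a$ and an isoparametric map $f^s:F^s_\Phi\to\g a^\Phi$ of maximal type such that
\[
f(n\exp(H)\cdot x)=f^s(x)+\pi_{\g v}H\qquad(n\in N_\Phi,\ H\in\g a_\Phi,\ x\in F^s_\Phi).
\]
\end{theorem}

\begin{proof}
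The space $\cL_0$ is Lagrangian, with respect to $\omega_v$ for generic $v$, in the sum of the $\g m^\lambda$ with $\lambda\in\g a^0$. It is isotropic for all $\omega_{v'}$, $v'\in\g v$, and hence invariant under $\ad(v)^{-1}\ad(v')$. This operator is the scalar $\langle\lambda,v'\rangle/\langle\lambda,v\rangle$ on $\g m^\lambda$. As $\g a^0\subset\g v$, it follows that $\cL_0$ is the sum of the $\cL^\lambda$ with $\lambda\in\g a^0$.

Let $\Psi$ be the set of indivisible roots $\lambda\in\g a^0$ for which $\cL^\lambda$ is not $\g a$-invariant. By Lemma~\ref{nonzero}, every element of $\g a$ orthogonal to $\Psi$ normalizes $\cL$. So $\Psi$ spans $\g a^0$. For $\lambda\in\Psi$ the limits of $\cL^\lambda$ in the directions $\pm v$ are different. By Lemma~\ref{levi} they are $\g g_\lambda\oplus\g g_{2\lambda}$ and $\g g_{-\lambda}\oplus\g g_{-2\lambda}$. Thus $\lambda\in\Sigma^+(v)$ if and only if $\langle\lambda,v\rangle>0$, and $\cL^\lambda$ meets both limits trivially. Roots not proportional to an element of $\Psi$ have the same sign in all $\Sigma^+(v)$.

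Consider the arrangement of hyperplanes $\lambda^\perp$, $\lambda\in\Psi$, in $\g v$. Let $\Phi\subset\Psi\cap\Sigma^+(v_0)$ consist of the roots defining the walls of the chamber of $v_0$. When $v$ crosses the wall $\alpha^\perp$, the positive system $\Sigma^+(v)$ changes only in the multiples of $\alpha$. So $\alpha$ is simple for $\Sigma^+=\Sigma^+(v_0)$. The set $\Phi$ spans $\g a^0$, whence $\g a_0=\g a_\Phi$. By Lemma~\ref{nonzero} we get $\cL\subset\g q_\Phi$.

Apply Lemma~\ref{jets}(ii) to an element of $\g a_\Phi$ on which all roots in $\Lambda\setminus\Phi$ are positive. It gives $X_v(x)\in\g q_\Phi$ for all $v$ and $x$, so $f$ is $N_\Phi$-invariant by \eqref{df}. Lemma~\ref{jets}(i) gives $f(\exp(H)\cdot x)=f(x)+\pi_{\g v}H$ for $H\in\g a_\Phi$.

Let $v\in\g v\cap\g a_\Phi$. Along $F^s_\Phi$ the field $v^*$ is normal to $F_\Phi^s$ and has length $|v|$, and $df_v(v^*)=|v|^2$. So $\nabla f_v=v^*$ there, and $f_v=0$ on $F^s_\Phi$. Thus $f^s=f|_{F^s_\Phi}$ has values in $\g a^\Phi$. The map $\pi_{\g a^\Phi}\circ f$ is $A_\Phi N_\Phi$-invariant, and so is its Laplacian, which is therefore a function of $\pi_{\g a^\Phi}\circ f$ alone. Hence $f^s$ is isoparametric. Its Lagrangian is $\cL_0$, which satisfies \eqref{maximal} by the second paragraph.
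\end{proof}

\section{A Cartan type identity}\label{secCartan}

In this section $f:M\to\g a$ is of maximal type. The function $D$ extends to an entire function on $\g a\otimes\mathbb C$.

\begin{proposition}\label{primitive}
Let $v$ be a unit vector in the open positive chamber. There is a meromorphic function $u$ on $\g a\otimes\mathbb C$ such that
\[
\tfrac12\Delta\log D+\tfrac14\langle\nabla\log D,\nabla\log D\rangle=|\rho|^2+\partial_vu .
\]
\end{proposition}

\begin{proof}
Denote the left-hand side by $\mathcal V$, so that $\mathcal V=D^{-1/2}\Delta D^{1/2}$ on $\g a$. Define $\mathcal A:M\to\g a$ by $\mathcal A(\bar n\exp(H)\cdot o)=H$ for $\bar n\in\exp(\theta\g n)$. The functions $e_k=\exp\langle-kv-\rho,\mathcal A\rangle$ satisfy $\Delta e_k=(k^2-|\rho|^2)e_k$.

Let $P=f^{-1}(0)$. For $y\in P$ and $H\in\g a$ put $y_H=\exp_y(\nabla f_H)$. In the coordinates $(y,H)$ the volume form of $M$ is $D(H)\,dy\,dH$, and
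\[
\Delta_M=\Delta_{\g a}+\langle\nabla\log D,\nabla\,\cdot\,\rangle+\Delta_{\rm leaf}.
\]

Consider the function $y\mapsto\langle v,\mathcal A(y_H)\rangle$ on $P$. Along $\exp(\g a)\cdot o$ the gradient of $\langle v,\mathcal A\rangle$ is $\nabla f_v$ and its Hessian is $C_v$. So $o$ is a critical point, with value $\langle v,H\rangle$. The differential of $y\mapsto y_H$ sends $\pi_{\g p}Z$ to $\pi_{\g p}\Ad(\exp(-H))Z$ for $Z\in\cL$. By \eqref{ab}, the Hessian at $o$ is the form
\[
2\bigl\langle C_v\,\pi_{\g p}\Ad(\exp(-H))Z^+,\ \pi_{\g p}\Ad(\exp(-H))Z'\bigr\rangle,\qquad Z,Z'\in\cL .
\]
Since $\cL\cap\theta\g n=0$, its determinant is a positive constant times $e^{-2\langle\rho,H\rangle}D(H)$. It is positive definite by Lemma~\ref{riccati}.

Choose a function $\chi$ on $P$ with small support and equal to $1$ near $o$. For $H$ near $0$ put
\[
I_k(H)=D(H)^{1/2}\int_P\chi(y)\,e_k(y_H)\,dy .
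\]
Laplace's method \cite[\S7.7]{Ho} gives, as $k\to\infty$, an expansion
\[
I_k(H)\sim c\,k^{-d/2}e^{-k\langle v,H\rangle}\bigl(1+u_1(H)k^{-1}+\cdots\bigr),
\]
which may be differentiated in $H$. The factor $c>0$ is independent of $H$, by the formula for the determinant. Integrating $\Delta_{\rm leaf}$ by parts produces an integral over the support of $d\chi$, which is exponentially smaller. So $\Delta I_k=(k^2-|\rho|^2+\mathcal V)I_k$ to all orders. Comparing coefficients gives $\mathcal V=|\rho|^2-2\partial_vu_1$.

It remains to see that $u_1$ is meromorphic. It is a polynomial in the inverse of the above Hessian and in the derivatives of positive order of $y\mapsto\mathcal A(y_H)$ at $o$. By Proposition~\ref{gauss} we can write $y_H=g(y)\exp(H)\cdot o$ with $g$ smooth and $g(o)=1$. In the open Bruhat cell, $g(y)=\bar n(y)a(y)m(y)\exp Z(y)$ with $a(y)\in A$, $m(y)\in Z_K(\g a)$, $Z(y)\in\g n$ and $Z(o)=0$. Then
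\[
\mathcal A(y_H)=H+\log a(y)+\mathcal A\bigl(\exp(\Ad(\exp(-H))Z(y))\cdot o\bigr).
\]
The derivatives in question are therefore polynomials in the functions $e^{-\langle\lambda,H\rangle}$, $\lambda\in\Sigma^+$.
\end{proof}

By \eqref{maximal}, $D(H)=\prod_\lambda D_\lambda(\langle\lambda,H\rangle)$, where $\lambda$ runs over the indivisible positive roots. In the notation of \eqref{ab}, $\cL^\lambda$ is a graph $b=\Theta_\lambda a$. Let $\epsilon$ be the operator on $\g m^\lambda\cap\g p$ that is $1$ on $\pi_{\g p}\g g_\lambda$ and $2$ on $\pi_{\g p}\g g_{2\lambda}$, and put $m_\lambda=\tr\epsilon$. Up to a constant factor,
\begin{equation}\label{Dlambda}
D_\lambda(z)=e^{-m_\lambda z}p_\lambda(e^{2z}),\qquad p_\lambda(s)=\det(1+s^\epsilon\Theta_\lambda)=1+c_\lambda s+\cdots .
\end{equation}
By Lemma~\ref{lagr}, $\epsilon\Theta_\lambda$ is symmetric and positive semidefinite, so $c_\lambda\geq0$. For $\alpha\in\Lambda$ the operator $\Theta_\alpha$ is invertible, so $c_\alpha>0$ and $\deg p_\alpha=m_\alpha$. No $p_\lambda$ has a positive real root, because $D>0$ on $\g a$.

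\begin{corollary}\label{cartan}
Let $z\in\mathbb C$ be a zero of $D_\beta$, and let $r$ be the constant term of the Laurent series of $D'_\beta/D_\beta$ at $z$. On the hyperplane $\langle\beta,H\rangle=z$ we have
\[
|\beta|^2r+\sum_{\lambda\neq\beta}\langle\beta,\lambda\rangle\,\frac{D'_\lambda}{D_\lambda}(\langle\lambda,H\rangle)=0 .
\]
\end{corollary}

\begin{proof}
Restrict $\mathcal V$ to the complex line with direction $v$ through a general point of the hyperplane. Its residue at that point is a nonzero multiple of the left-hand side. By Proposition~\ref{primitive} the residue vanishes.
\end{proof}

\begin{theorem}\label{orthogonal}
If $M$ admits an isoparametric map $f$ of maximal type, then its simple roots are mutually orthogonal. Thus $M$ is a product of hyperbolic spaces, and $f$ is a product of isoparametric maps of maximal type on the factors.
\end{theorem}

\begin{proof}
Suppose that $\alpha,\beta\in\Lambda$ are adjacent, with $|\alpha|\leq|\beta|$. The $\beta$-string through $\alpha$ is $\alpha,\alpha+\beta$, and $\langle\beta,\alpha+\beta\rangle=-\langle\beta,\alpha\rangle\neq0$. Choose a zero $z$ of $D_\beta$. Using \eqref{Dlambda}, expand the identity of Corollary~\ref{cartan} as a power series in the variables $e^{2\langle\gamma,H\rangle}$, $\gamma\in\Lambda\setminus\{\beta\}$. The coefficient of $e^{2\langle\alpha,H\rangle}$ gives
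\[
c_\alpha=c_{\alpha+\beta}\,e^{2z}.
\]
Since $c_\alpha>0$ and $c_{\alpha+\beta}\geq0$, the root $e^{2z}$ of $p_\beta$ is real and positive. This is a contradiction.

Now let $\alpha\in\Lambda$. All $X_\alpha(x)$ are conjugate to $\alpha$, so they lie in the corresponding simple ideal of $\g g$. Hence $f_\alpha$ is a function on that factor. Its Laplacian is $|\alpha|^2(D_\alpha'/D_\alpha)(f_\alpha)$, and its Lagrangian is $\cL^\alpha$.
\end{proof}

\section{Isoparametric foliations on hyperbolic spaces}\label{secRankOne}

In this section $M$ is a hyperbolic space over $\mathbb F\in\{\R,\mathbb C,\mathbb H,\mathbb O\}$, scaled so that the simple root $\alpha$ has length one, and $f:M\to\R$ is of maximal type. We put $p=\dim\g g_{2\alpha}=\dim_\R\mathbb F-1$ and $m=\dim\g g_\alpha+2p$. Our aim is the following result.

\begin{theorem}\label{rankone}
The level sets of $f$ form a foliation congruent to the solvable foliation.
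\end{theorem}

Let $\xi=\nabla f$. The tangent space of a level set splits as $\mathcal H\oplus\mathcal J$, where $\mathcal H$ and $\mathcal J$ are the eigenspaces of $C_\xi$ for the eigenvalues $1$ and $2$. Thus $\dim\mathcal J=p$, and $\R\xi\oplus\mathcal J$ is the $\mathbb F$-line through $\xi$. Let $S$ be the restriction of the Hessian of $f$ to $\mathcal H\oplus\mathcal J$.

\begin{lemma}\label{pencil}
After adding a constant to $f$ we have $h(t)=m\tanh t$. At every point of $P=f^{-1}(0)$,
\[
\det(1+sS+s^2\pi_{\mathcal J})=1\qquad\text{for all }s .
\]
\end{lemma}

\begin{proof}
By \eqref{Dlambda}, $D(t)$ is a multiple of $\prod_j\sinh^{d_j}(t-t_j)$, where the $t_j\in\mathbb C/\pi i\mathbb Z$ are distinct and $\sum d_j=m$. Corollary~\ref{cartan} reads
\begin{equation}\label{equil}
\sum_{j\neq l}d_j\coth(t_l-t_j)=0\qquad\text{for all }l .
\end{equation}
The real part of $\coth t$ has the sign of the real part of $t$. Taking $t_l$ with maximal real part, we see that all $t_j$ have the same real part. We normalize $f$ so that $t_j=i\vartheta_j$ with $\vartheta_j\in[0,\pi)$.

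Solving the Jacobi equation at a point of $P$ gives
\[
D(t)=\cosh^m(t)\,\det(1+sS+s^2\pi_{\mathcal J}),\qquad s=\tanh t .
\]
If $\vartheta_j\neq\pi/2$, then for $s=i\tan\vartheta_j$ some complex vector $z\neq0$ lies in the kernel of this pencil. Taking the real part of the Hermitian product with $z$ gives $|z|^2=\tan^2\vartheta_j\,|\pi_{\mathcal J}z|^2$. Hence all $\vartheta_j$ lie in $[\pi/4,3\pi/4]$.

Apply \eqref{equil} to the smallest $\vartheta_l$. All numbers $\cot(\vartheta_j-\vartheta_l)$ are nonnegative, so they vanish. Since $D$ is real, either $D=\cosh^mt$ or $D=\cosh^{m/2}2t$. In the second case the determinant is $(1+s^2)^{m/2}$. Its first coefficients give $\tr S=0$ and $p-\frac12\tr S^2=m/2$, which contradicts $m>2p$.
\end{proof}

If $p=0$, the lemma gives $S=0$. Then $P$ is a totally geodesic hypersurface and Theorem~\ref{rankone} follows. From now on $p\geq1$.

By Lemma~\ref{pencil} the pencil is positive definite for all real $s$. This forces $\langle Sz,z\rangle=0$ for $z\in\mathcal H$. Write
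\[
S=\begin{pmatrix}0&b\\ b^*&a\end{pmatrix}\ \text{ on }\mathcal H\oplus\mathcal J,\qquad E=1-b^*b .
\]
The Schur complement $1+sa+s^2E$ is positive definite and has determinant $1$ for all real $s$. Therefore
\begin{equation}\label{aE}
E\geq0,\qquad\det E=0,\qquad\tr a=0,\qquad\langle az,z\rangle^2\leq4|z|^2\langle Ez,z\rangle\quad(z\in\mathcal J).
\end{equation}

For $z\in\mathcal H$ the vector $\nabla_z\xi=Sz$ lies in the $\mathbb F$-line through $\xi$. So this line, and with it $\mathcal H$, is parallel in the directions of $\mathcal H$. By analyticity, $P$ is foliated by the totally geodesic $\mathbb F$-hyperplanes $\exp_x(\mathcal H_x)$. Every $\mathbb F$-hyperplane contained in $P$ is tangent to $\mathcal H$, and hence is one of these rulings.

We study $P$ through its rulings. Let $\Pi$ be an $\mathbb F$-hyperplane, $G_\Pi$ its stabilizer, and $\g g=\g h\oplus\g e$ the decomposition into the $(\pm1)$-eigenspaces of the reflection in $\Pi$. The space $G/G_\Pi$ of all $\mathbb F$-hyperplanes is a pseudo-Riemannian symmetric space, with tangent space $(\g e,B)$ at $\Pi$.

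Take $o\in\Pi$. Then $\g e\cap\g p=\nu_o\Pi$, and $\g e\cap\g k=[T_o\Pi,\eta]$ for any unit vector $\eta\in\nu_o\Pi$. So every element of $\g e$ has the form $r\eta+r'[H_0,\eta]$ with unit vectors $\eta\in\nu_o\Pi$ and $H_0\in T_o\Pi$. Here $\eta\pm[H_0,\eta]$ are eigenvectors of $\ad H_0$ with eigenvalues $\pm1$, and $K\cap G_\Pi$ is transitive on the pairs $(\eta,H_0)$. Two facts follow.
\begin{itemize}
\item Every $y\in\g e$ with $B(y,y)=1$ is the transvection along a unit normal vector of $\Pi$ at some point.
\item The group $G_\Pi$ is transitive on the nonzero null vectors of $\g e$, and each of them lies in $\g g_1$ for the gradation $\g g=\bigoplus_{k=-2}^2\g g_k$ defined by some $\ad H_0$.
\end{itemize}
For such a gradation we have $\g g_{\pm2}\subset\g h$ and $\g e=\g e_{-1}\oplus\g e_0\oplus\g e_1$, with $\g e_0\subset\g k$ and $\dim\g e_{\pm1}=p+1$. By $\g{sl}_2$-theory, for $0\neq x\in\g g_{\pm1}$ the map $\ad x$ is injective on each $\g g_k$ with $k$ of the opposite sign.

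The map sending a point of $P$ to its ruling has constant rank and connected fibres. Its image is an immersed submanifold $\cR\subset G/G_\Pi$ of dimension $p$. For $\Pi\in\cR$ let $W=T_\Pi\cR\subset\g e$, let $W^\perp$ be its $B$-orthogonal space in $\g e$, and let $\II:W\times W\to\g e/W$ be the second fundamental form. Put
\[
\Gamma_y(w)=\tfrac13\bigl(B([w,[w,y]],y)-B(y,y)B(w,w)\bigr).
\]

\begin{lemma}\label{rulings}
The form $B$ is positive semidefinite and degenerate on $W$. Let $y\in W^\perp$ with $B(y,y)>0$. Then $\Gamma_y$ is positive definite on $W$, the form $B(\II,y)$ has trace zero with respect to $\Gamma_y$, and
\begin{equation}\label{ineq}
B(\II(w,w),y)^2\leq4B(w,w)\,\Gamma_y(w)\qquad(w\in W).
\end{equation}
\end{lemma}

\begin{proof}
At each point of $\Pi$, evaluation of Killing fields maps $W$ isomorphically onto $\mathcal J$. So, up to a factor, $y$ is the transvection along $\xi$ at some point of $\Pi$. We take this point as $o$, with $y=\xi$. Write $w=w_{\g p}+w_{\g k}$. The operator $\ad(y)^2$ is $4$ on $\mathcal J$ and $1$ on $\g e\cap\g k$. Hence
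\begin{equation}\label{Gamma}
\Gamma_y(w)=|w_{\g p}|^2\qquad\text{for all }w\in\g e\text{ with }B(w,y)=0 .
\end{equation}

Let $w\in W$. Differentiating $\langle w^*,\xi\rangle=0$ along $\Pi$ gives $bw_{\g p}=\pm[w_{\g k},y]$, a vector of length $|w_{\g k}|$. So $\langle Ew_{\g p},w_{\g p}\rangle=B(w,w)$.

If $\exp(tw+\frac12t^2w'+\cdots)\Pi$ is a curve in $\cR$ with $w'\in\g e$, then $w'$ represents $\II(w,w)$. The curve $\exp(tw+\frac12t^2w'+\cdots)\cdot o$ lies in $P$. Its acceleration is $w'^*+\nabla_{w^*}w^*$, and the second term is tangent to $\Pi$. So $\langle aw_{\g p},w_{\g p}\rangle=-B(\II(w,w),y)$. The assertions now follow from \eqref{aE}.
\end{proof}

Let $W^0\neq0$ be the radical of $W$. It consists of all null vectors of $W$. By \eqref{ineq}, $\II(\nu,\nu)=0$ for $\nu\in W^0$.

\begin{lemma}\label{nullgeo}
If $\dim W^0$ is constant near $\Pi$, then $\exp(\nu)\Pi\subset P$ for all $\nu\in W^0$.
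\end{lemma}

\begin{proof}
Let $\nu$ be a local section of $W^0$ and $w$ a vector field on $\cR$. Then $\nabla_\nu\nu$ is tangent to $\cR$, and
\[
B(\nabla_\nu\nu,w)=-B(\nu,\nabla_w\nu)-B(\nu,[\nu,w])=0 .
\]
So $\nabla_\nu\nu\in W^0$, which means that the geodesic spray is tangent to the bundle $W^0$. Hence $\exp(t\nu)\Pi\subset P$ for small $t$, and for all $t$ because $f$ is analytic.
\end{proof}

Fix $0\neq\nu\in W^0$ and a gradation with $\nu\in\g e_1$. Subscripts will denote components for this gradation. The operator $R=\ad(\nu)^2$ maps $\g e_{-1}$ to $\g e_1$ and vanishes on $\g e_0\oplus\g e_1$. Since $B$ is nonnegative on $W$ and negative definite on $\g e_0$,
\begin{equation}\label{cap}
W\cap(\g e_0\oplus\g e_1)=W\cap\g e_1\subset W^0 .
\end{equation}

\begin{lemma}\label{polarized}
For all $w\in W$ and all $y\in W^\perp$,
\[
3B(\II(w,\nu),y)^2\leq B(w,w)\,B(Ry_{-1},y_{-1}).
\]
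In particular, $\II(w,\nu)\in(W+\g e_1)/W$.
\end{lemma}

\begin{proof}
If $B(y,y)>0$, replace $w$ by $w+t\nu$ in \eqref{ineq} and let $t\to\infty$. This gives the inequality for such $y$.

Put $j=\dim W\cap\g e_1$. By \eqref{cap} the projection of $W$ to $\g e_{-1}$ has dimension $p-j$, so $\dim W^\perp\cap\g e_1=j+1$. Choose $\nu'\in W^\perp\cap\g e_1$ with $\nu'\notin W$. Then $B(\nu',\cdot)$ does not vanish on $W^\perp$. If $y\in W^\perp$ and $B(\nu',y)>0$, the inequality holds for $y+t\nu'$ when $t$ is large, and its right-hand side does not depend on $t$. So $B(\II(w,\nu),\nu')=0$, and the inequality holds for $y$. Symmetry and continuity give it for all $y\in W^\perp$.

For the last assertion, take $y\in W^\perp\cap(\g e_0\oplus\g e_1)$ and note that $(\g e_0\oplus\g e_1)^\perp=\g e_1$.
\end{proof}

\begin{lemma}\label{jacobi}
Let $g(s)$ be a curve in $G$ with $g(0)=1$ such that $g(s)\exp(t\nu)\Pi\subset P$ for all $s$ and $t$. Put $Y=g'(0)$. If $Y_{-2}=0$, then $\pi_{\g e}Y\in\g e_1$.
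\end{lemma}

\begin{proof}
Let $W(t)$ be the tangent space of $\exp(-t\nu)\cR$ at $\Pi$. It contains $\nu$ and the vector $J(t)=\pi_{\g e}e^{-t\ad\nu}Y$, and $J'(t)$ represents $\II(J(t),\nu)$. Put $\beta=(\pi_{\g e}Y)_{-1}$. Since $Y_{-2}=0$,
\[
J(t)=\pi_{\g e}Y+tu+\tfrac12t^2R\beta\qquad\text{for some }u\in\g e_0\oplus\g e_1 .
\]
By Lemma~\ref{polarized} and \eqref{cap}, $J'(t)\in\g e_1$, and so $u\in\g e_1$. With $c=B(R\beta,\beta)$ we get $B(J,J)=ct^2+O(t)$.

The vector $J(t)$, and hence $\beta$, is $B$-orthogonal to $W(t)\cap\g e_1$. So there is $y\in W(t)^\perp$ with $y_{-1}=\beta$. Lemma~\ref{polarized} now gives
\[
3\bigl(ct+B(u,\beta)\bigr)^2\leq\bigl(ct^2+O(t)\bigr)\,c\qquad\text{for all }t ,
\]
and therefore $c=0$. As $B(\nu,\beta)=0$, the bracket $[\nu,\beta]$ lies in $\g k$, so $c=|[\nu,\beta]|^2$. Hence $\beta=0$, and \eqref{cap} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rankone}]
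We work on an open subset of $\cR$ where $\dim W^0$ is constant. Choose a hypersurface of it transversal to $\nu$ and a section of $W^0$ along this hypersurface extending $\nu$. Extend the section along the null geodesics of Lemma~\ref{nullgeo}. By transitivity on null vectors we obtain a smooth map $g$ from an open subset of $\cR$ to $G$ with the following properties:
\[
g(s)\Pi=s,\qquad g(s)\exp(t\nu)\Pi\subset P\ \text{ for all }t,\qquad \nu\in\operatorname{im}(g^{-1}dg)_s .
\]
Let $U_1(s)\subset\g e$ be the image under $\pi_{\g e}\circ g^{-1}dg$ of the kernel of $(g^{-1}dg)_{-2}$ at $s$. It contains $\nu$. By Lemma~\ref{jacobi} it lies in $\g e_1$, and by Lemma~\ref{nullgeo}
\begin{equation}\label{leaves}
g(s)\exp(x)\Pi\subset P\qquad(x\in U_1(s)).
\end{equation}
Choose a point near which $\dim U_1(s)$ is constant, say equal to $j\geq1$. After translating $P$ we may assume that this point is $\Pi$ and that $g(\Pi)=1$. Put $U_1=U_1(\Pi)$.

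Suppose first that $j=p$. Then $\exp(U_1)\Pi$ is the orbit through $o$ of the subgroup with Lie algebra
\[
\R H_0\oplus U_1\oplus(\g h\cap\g g_1)\oplus\g g_2=\g a\oplus(\g n\ominus\ell),\qquad\ell=\g e_1\ominus U_1 ,
\]
where now $\g a=\R H_0$ and $\g n=\g g_1\oplus\g g_2$. This orbit is a closed hypersurface contained in the connected hypersurface $P$, so it equals $P$. The level sets of $f$ are its equidistant hypersurfaces, and the theorem follows.

It remains to exclude $j<p$. In this case $\g i=(dg(W))_{-2}\subset\g g_{-2}$ has dimension $p-j>0$. Let $\delta_\varepsilon=\exp(\log\varepsilon\,H_0)$. It preserves $\Pi$ and acts on $\g g_k$ by $\varepsilon^k$. By Lemma~\ref{volume}, a subsequence of $f\circ\delta_\varepsilon^{-1}$ converges as $\varepsilon\to0$ to an isoparametric map with the same $h$. Lemma~\ref{rulings} applies to its zero set $P_\infty$. Let $\cR_\infty$ be its manifold of rulings and $U=T_\Pi\cR_\infty$.

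In local coordinates on $\cR$ centred at $\Pi$, the elements $\delta_\varepsilon g(\varepsilon^2w)\delta_\varepsilon^{-1}$ converge to $\exp(dg(w)_{-2})$. So \eqref{leaves} shows that $P_\infty$ contains
\[
\exp(\iota)\exp(x)\Pi=\exp(x+[\iota,x])\Pi\qquad(\iota\in\g i,\ x\in U_1).
\]
The vectors $x+[\iota,x]$ form a cone, so they lie in $U$. For $x\neq0$ the space $[\g i,x]\subset\g e_{-1}$ has dimension $p-j$. Since $\dim U=p$, we get $U=U_1\oplus U_{-1}$, where $U_{-1}=[\g i,x]$ for every nonzero $x\in U_1$. For $\iota\neq0$ the map $x\mapsto[\iota,x]$ is injective, and so
\begin{equation}\label{small}
j\leq p-j .
\end{equation}
The cone is dense in $U$, so $\cR_\infty$ coincides with $\exp(U)\Pi$ near $\Pi$. As $B$ is semidefinite on $U$ and zero on $U_{\pm1}$, it vanishes on $U$.

In normal coordinates $\cR_\infty$ is thus a linear subspace. Its second fundamental form at $\exp(u)\Pi$ is given by the Christoffel symbols:
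\[
\II(w,w)=\pm\tfrac23[w,[w,u]]+O(|u|^2).
\]
Let $y\in U^\perp$ with $B(y,y)>0$, and let $w_1,\dots,w_p$ be a $\Gamma_y$-orthonormal basis of $U$. To first order in $u$, the trace condition of Lemma~\ref{rulings} gives $\sum_iB([w_i,[w_i,u]],y)=0$. This says that the derivative of $\det\Gamma_y|_U$ with respect to $y$ in the direction $u$ is zero. Since $U\subset U^\perp$, it follows that
\begin{equation}\label{detconst}
\det\Gamma_{y+tu}|_U\ \text{ is independent of }t\qquad(u\in U).
\end{equation}

Put $\g b=\theta U_{-1}\subset\g e_1$. Since $B$ vanishes on $U$, we have an orthogonal decomposition $\g e_1=U_1\oplus\g b\oplus\R\eta$ with $\eta\neq0$. Let $y=\eta-\theta\eta\in U^\perp\cap\g p$. For $0\neq Z\in\g g_2$ the operator $J_Z:x\mapsto[Z,\theta x]$ on $\g e_1$ is skew-symmetric and invertible. Hence $Z\mapsto J_Z\eta$ maps $\g g_2$ onto $\g e_1\ominus\R\eta$, and we can choose $Z$ with $J_Z\eta=-u$ for some nonzero $u\in U_1$. Then $y+tu=\Ad(\exp tZ)y$. By \eqref{Gamma} and the $G_\Pi$-invariance of $\Gamma$,
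\[
\Gamma_{y+tu}(x+\theta x')=\text{const}\cdot|x-x'-tJ_Zx'|^2\qquad(x\in U_1,\ x'\in\g b).
\]
Moreover $\langle J_Z\g b,\eta\rangle=\langle\g b,u\rangle=0$. So the determinant in \eqref{detconst} is a constant multiple of $\det(1+t\,\pi_{\g b}J_Z|_{\g b})^2$. The operator $\pi_{\g b}J_Z|_{\g b}$ is skew-symmetric, so \eqref{detconst} forces it to vanish. Thus $J_Z$ maps $\g b\oplus\R\eta$ injectively into $U_1$. This gives $p-j+1\leq j$, contradicting \eqref{small}.
\end{proof}

\section{Classification}\label{secClass}

We can now prove part (ii) of the Main Theorem. Let $\cF$ be an isoparametric foliation on $M$, given by an isoparametric map $f$. By Theorem~\ref{reduction} there is a horospherical decomposition $M=F^s_\Phi\times A_\Phi\times N_\Phi$ in which $\cF$ is the product of the foliation defined by $f^s$, the foliation of $A_\Phi$ by translates of $V=\g a\ominus\g v$, and $N_\Phi$. By Theorem~\ref{orthogonal}, $\Phi$ is orthogonal and $f^s$ is a product of maps of maximal type on the hyperbolic factors of $F^s_\Phi$. By Theorem~\ref{rankone}, each of these defines a solvable foliation.

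An element of the semisimple subgroup with Lie algebra $[\g l_\Phi,\g l_\Phi]$ moves these solvable foliations into standard position. It centralizes $A_\Phi$ and normalizes $N_\Phi$, so it maps $\cF$ to $\cF_{\Phi,V}$. This completes the proof of the Main Theorem.

We conclude with the consequence for hypersurfaces. Recall that a hypersurface is isoparametric if, locally, it and its nearby parallel hypersurfaces have constant mean curvature.

\begin{corollary}
Let $P$ be a connected complete isoparametric hypersurface without focal points in a symmetric space $M$ of noncompact type. Then $P$ is congruent to an orbit of the subgroup of $AN$ with Lie algebra
\begin{itemize}
\item[(i)] $(\g a\ominus\ell)\oplus\g n$, where $\ell$ is a line in $\g a$, or
\item[(ii)] $\g a\oplus(\g n\ominus\ell)$, where $\ell$ is a line in the root space of a simple root.
\end{itemize}
In particular, every connected complete inhomogeneous isoparametric hypersurface of $M$ has a focal point.
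\end{corollary}

\begin{proof}
Passing to a double cover if necessary, choose a unit normal field. The normal exponential map $P\times\R\to M$ is a local diffeomorphism. The proof of Lemma~\ref{riccati} bounds the shape operators of all parallel hypersurfaces by a constant $c$. So the pulled-back metric $dt^2+g_t$ satisfies $g_t\geq e^{-2c|t|}g_0$ and is complete. The map is therefore a covering, and hence a diffeomorphism.

Along each normal geodesic the mean curvature of the parallel hypersurfaces is analytic in $t$. For small $t$ it is locally independent of the geodesic, so it is independent of the geodesic for all $t$. Thus $P$ is a leaf of an isoparametric foliation of codimension one. The foliations $\cF_{\Phi,V}$ of codimension one are those in (i) and (ii).
\end{proof}

\end{document}
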